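\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pnklt}{pNklt}

\title[Monodromy of the potentially non-klt locus]{Monodromy of the potentially non-klt locus and unboundedness of complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that complements of log canonical Fano varieties of fixed dimension are unbounded in every positive characteristic. The proof realizes any group generated by finitely many involutions of $\PP^1$ as the monodromy of the potentially non-klt locus of a rational variety with big anticanonical divisor. In characteristic zero, this variety is of Calabi-Yau type exactly when the group is finite or preserves a pair of points. As a further application, we find a complex log canonical weak Fano pair whose anti-log canonical divisor has a continuous semipositive metric, but which has no complement.
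\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A projective variety $X$ is of Calabi-Yau type if it has an \emph{$m$-complement} for some $m$, that is, an effective $\Q$-divisor $\Delta$ such that $(X,\Delta)$ is lc and $m(K_X+\Delta)\sim0$. There are two basic questions about this notion: when does a complement exist, and how large must $m$ be?

Choi and Park \cite{CP} approached the first question through potential discrepancies. They proved in characteristic zero that a variety with big anticanonical divisor is of Fano type if and only if it is potentially klt. They also observed that a potentially lc variety need not be of Calabi-Yau type, and they left open the characterization of Calabi-Yau type in these terms \cite[Section 5]{CP}. Earlier, Gongyo \cite{G} had constructed lc weak Fano pairs without complements from cones over varieties with nef anticanonical divisor.

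For the second question, Shokurov \cite{S} conjectured that $m$ can be bounded in terms of the dimension. In characteristic zero this holds for varieties of Fano type by Birkar \cite{B}, for lc Fano threefolds by Xu \cite{X}, and for threefolds of Calabi-Yau type, both globally and locally, by Filipazzi, Moraga and Xu \cite{FMX}. Shokurov restricted himself to characteristic zero after pointing out the behavior of wild fibers of elliptic fibrations. That phenomenon concerns the relative case with numerically trivial canonical divisor, and does not settle the case of Fano varieties or of singularities. Indeed, bounded complements exist for fibered threefolds of Fano type in large characteristic (\cite{J1}; see also \cite{J2}). Our main result is that for lc Fano varieties the bound fails in every positive characteristic.

\begin{theorem}[=Theorems \ref{thm-pairs} and \ref{thm-fano}]\label{main1}
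Let $p$ be a prime and $N$ a positive integer. The following exist over $\overline{\F}_p$.
\begin{enumerate}
\item In every dimension $n\geq6$, an lc Fano variety with no $m$-complement for any $m\leq N$.
\item In every dimension $n\geq4$, an lc Fano pair with reduced boundary, and a closed point in no neighborhood of which the pair has an $m$-complement with $m\leq N$.
\item If $p$ is odd, an lc Fano threefold with no $m$-complement for any $m<p/2$.
\end{enumerate}
\end{theorem}

In (1) and (2), both the characteristic and the dimension stay fixed as $N$ grows. Part (3) shows that the theorems of \cite{X} and \cite{FMX} have no uniform extension to large characteristic.

These examples come from a construction in which the first question has a complete group-theoretic answer.

\begin{theorem}[=Corollary \ref{cor-pnklt} and Theorem \ref{thm-cy}]\label{main2}
Let $\sigma_1,\dots,\sigma_r$, $r\geq2$, be distinct involutions of $\PP^1$ over an algebraically closed field, and let $\Gamma$ be the group they generate. There is a rational $\Q$-factorial terminal projective variety $X$ of dimension $r+1$ with the following properties.
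\begin{enumerate}
\item $-K_X$ is big and $X$ is potentially lc.
\item $\pnklt(X)$ is a union of $r$ ruled surfaces with a common bisection $Z\simeq\PP^1$, and the $i$-th ruling induces $\sigma_i$ on $Z$.
\item If $X$ is of Calabi-Yau type, then $\Gamma$ is finite or preserves a set of two points. The converse holds in characteristic zero, and for finite $\Gamma$ in every characteristic.
\end{enumerate}
\end{theorem}

We call $\Gamma$ the \emph{monodromy} of $\pnklt(X)$. Since potential discrepancies do not detect Calabi-Yau type, one may hope that the finer singularities of positively curved metrics do. Taking $\Gamma$ inside a compact group shows that even a continuous metric does not suffice.

\begin{theorem}[=Theorem \ref{thm-metric} and Example \ref{ex-real}]\label{main3}
There is a complex projective lc pair $(X,S)$ of dimension four such that $-(K_X+S)$ is big and has a continuous metric of semipositive curvature, but $X$ is not of Calabi-Yau type.
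\end{theorem}

All three theorems rest on the following description of anticanonical sections along $Z$. It holds in every characteristic and uses no vanishing theorem.

\begin{proposition}[=Propositions \ref{prop-extension} and \ref{prop-forced}]
The variety $X$ carries a reduced divisor $S$ such that $(X,S)$ is lc and $L=-(K_X+S)$ is nef and big. A section of $mL|_Z$ extends to $X$ if and only if it descends to each $Z/\sigma_i$. Every $m$-complement of $X$, whether or not it contains $S$, determines such a section whose zeros have multiplicity at most $m$.
\end{proposition}

The rulings above are $\PP^1$-links in the sense of Koll\'ar \cite[Chapter 4]{K2}. Invariance of sections under such links is central in \cite{F} and \cite{FMX}. Koll\'ar \cite{K1} used gluing relations of infinite order to construct pathological normal crossing surfaces, and Keel \cite{Ke} exploited the finiteness of gluing data over finite fields. The new point here is that an arbitrary group $\Gamma$ as above can be forced on a normal projective variety with big anticanonical divisor.

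Our varieties are not of Fano type, so we do not decide whether Birkar's theorem holds in positive characteristic. Nor do we characterize Calabi-Yau type for arbitrary varieties; in particular, we do not settle the questions of Schwede and Smith \cite{SS} on characterizations by Frobenius splittings.

Section \ref{sec-prelim} fixes notation and recalls the results we quote. We construct $X$ in Section \ref{sec-construction} and study its anticanonical sections in Section \ref{sec-pnklt}. Theorems \ref{main2}, \ref{main1} and \ref{main3} are completed in Sections \ref{sec-cy}, \ref{sec-unbounded} and \ref{sec-metric}, in this order.

\section{Preliminaries}\label{sec-prelim}

We work over an algebraically closed field $k$ of arbitrary characteristic, and use the terminology of \cite{K2}.

\subsection{Pairs and complements}
An \emph{lc Fano pair} is a projective lc pair $(X,S)$ with $-(K_X+S)$ ample. If $S=0$, we speak of an \emph{lc Fano variety}. For $S$ reduced or zero, an \emph{$m$-complement} of $(X,S)$ is a divisor $S+\Delta$ with $\Delta\geq0$ such that $(X,S+\Delta)$ is lc and $m(K_X+S+\Delta)\sim0$. We quote two results.

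\begin{theorem}[{\cite[Theorem 1]{T}; Bertini's theorem in characteristic zero}]\label{thm-tanaka}
Let $(X,S)$ be a projective lc pair admitting a log resolution, and $L$ a semiample $\Q$-divisor. There is an effective $\Delta\sim_\Q L$ such that $(X,S+\Delta)$ is lc.
\end{theorem}

\begin{theorem}[\cite{Ka}]\label{thm-kawakita}
In characteristic zero, let $T$ be a smooth divisor on a smooth variety $X$, and $\Delta\geq0$ a $\Q$-divisor having no common component with $T$. Then $(X,T+\Delta)$ is lc near $T$ if and only if $(T,\Delta|_T)$ is lc.
\end{theorem}

The easy direction of adjunction holds in every characteristic, in the following form.

\begin{lemma}\label{lem-adjunction}
Let $w_1,\dots,w_r,s$ be regular parameters at a smooth closed point $x\in X$, and let $Z=\{w_1=\dots=w_r=0\}$. Suppose that
$$f\equiv g\,(w_1\cdots w_r)^m \mod (w_1,\dots,w_r)^{rm+1}.$$
If $(X,\frac1m\dv f)$ is lc at $x$, then $g|_Z$ is nonzero and $\ord_x(g|_Z)\leq m$.
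\end{lemma}

\begin{proof}
Otherwise $g\in(s^{m+1},w_1,\dots,w_r)$. Let $v$ be the monomial valuation with $v(w_i)=m+1$ and $v(s)=1$. Its log discrepancy is $r(m+1)+1$, while $v(f)\geq(m+1)(rm+1)>m(r(m+1)+1)$.
\end{proof}

\subsection{Potential discrepancies}
Suppose that $-K_X$ is $\Q$-Cartier and big. Following \cite{CP}, the \emph{potential discrepancy} of a prime divisor $F$ over $X$ is
$$\overline a(F;X)=a(F;X)-\inf\{\ord_FD\mid 0\leq D\sim_\Q-K_X\}.$$
The variety $X$ is \emph{potentially lc} if $\overline a(F;X)\geq-1$ for all $F$. A point belongs to the \emph{potentially non-klt locus} $\pnklt(X)$ if, for every $\epsilon>0$, it lies in the center of some $F$ with $\overline a(F;X)\leq-1+\epsilon$.

\subsection{Involutions of a conic}
Let $Z=\{q=0\}\subset\PP^2$ be a smooth conic, where $q\in k[z]=k[z_0,z_1,z_2]$. Fix distinct automorphisms $\sigma_1,\dots,\sigma_r$ of $Z$ of order two, with $r\geq2$, and let $\Gamma$ be the group they generate.

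The quotient map $\rho_i:Z\to Z/\sigma_i\simeq\PP^1$ is given by a base point free pencil in $|\OO_Z(1)|$. It is therefore the projection from a point $P_i\notin Z$, and the points $P_i$ are distinct. Choose linear coordinates $x_i,y_i,t_i$ with $P_i=\{x_i=y_i=0\}$, and define the graded ring
$$B=\bigcap_{i=1}^r k[x_i,y_i]\ \subset\ k[z]/(q).$$
Thus $B_m$ consists of the sections of $\OO_Z(m)$ that descend along every $\rho_i$.

\begin{lemma}\label{lem-invariants}
The divisor of a nonzero element of $B_m$ is $\Gamma$-invariant of degree $2m$. Conversely, if $D$ is an effective $\Gamma$-invariant divisor of degree $m$, then $2D$ is the divisor of an element of $B_m$.
\end{lemma}

\begin{proof}
The first assertion is clear. For the second, $2D=D+\sigma_iD=\rho_i^*\rho_{i*}D$ for every $i$.
\end{proof}

We also use the following consequence of Dickson's classification.

\begin{theorem}[{\cite[Chapter XII]{D}}]\label{thm-dickson}
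A finite subgroup of $\operatorname{PGL}_2(\overline\F_p)$ all of whose orbits on $\PP^1$ have more than $60$ points is conjugate to $\operatorname{PSL}_2(\F_Q)$ or $\operatorname{PGL}_2(\F_Q)$ for some power $Q$ of $p$.
\end{theorem}

\section{Varieties with prescribed monodromy}\label{sec-construction}

In this section, we construct the pair $(X,S)$. Put
$$R=k[z,w_1,\dots,w_r]/(w_1+\dots+w_r-q),\qquad \deg z_l=1,\quad\deg w_j=2.$$
For each $i$, eliminating $w_i$ identifies $R$ with the polynomial ring in $x_i,y_i,t_i$ and the $w_j$ with $j\neq i$. Hence $X_0=\operatorname{Proj}R$ is the weighted projective space $\PP(1,1,1,2,\dots,2)$ of dimension $r+1$, and $-K_{X_0}=\OO(2r+1)$.

The ideal $I_i=(w_j:j\neq i)$ defines a plane $\operatorname{Proj}k[z]\subset X_0$. Any two of these $r$ planes meet exactly in the conic $Z=\{w_1=\dots=w_r=0\}$. We regard $P_i$ as a point of the $i$-th plane. It is a smooth point of $X_0$, and $w_i(P_i)\neq0$. Let $v_i$ be the monomial valuation of $R$ with
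$$v_i(t_i)=0,\qquad v_i(x_i)=v_i(y_i)=1,\qquad v_i(w_j)=5\quad(j\neq i).$$
Let $\pi:X\to X_0$ be the weighted blow-up of $P_1,\dots,P_r$ with these weights. We use the following notation:
\begin{itemize}
\item $E_i$ is the exceptional divisor over $P_i$, $E=\sum E_i$, and $H=\pi^*\OO(1)$;
\item $S_i$ is the strict transform of $\{w_i=0\}$, and $S=\sum S_i$;
\item $W_i=\bigcap_{j\neq i}S_j$ is the strict transform of the $i$-th plane, and $W=\bigcup W_i$.
\end{itemize}
Then $-K_X\sim(2r+1)H-(5r-4)E$ and $S\sim2rH-5(r-1)E$, so that
$$L:=-(K_X+S)\sim H-E.$$
For integers $a,b\geq0$, we have
\begin{equation}\label{eq-sections}
H^0(X,aH-bE)=\{f\in R_a\mid v_i(f)\geq b\text{ for all }i\}.
\end{equation}

\begin{lemma}\label{lem-basic}
\begin{enumerate}
\item $X$ is rational, $\Q$-factorial, Cohen-Macaulay and terminal. The divisors $S$ and $10K_X$ are Cartier. The pair $(X,S)$ is lc, is log smooth along $W$, and admits a log resolution.
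\item $W_i$ is the blow-up of $\PP^2$ at $P_i$. Its ruling extends $\rho_i$, and, denoting it by the same letter, $L|_{W_i}=\rho_i^*\OO(1)$.
\item The sections $w_iw_j$, $i\neq j$, of $M:=4H-5E$ have common zero set $W$.
\item $L\sim_\Q\lambda M+A$ with $\lambda>0$ and $A$ ample. The divisor $L$ is nef and big.
\end{enumerate}
\end{lemma}

\begin{proof}
Near $Z$, the $w_i$ are part of a system of regular parameters. The preimages of the sets $\{w_i\neq0\}$ cover $X\setminus Z$. The $i$-th of them is open in the toric variety obtained by blowing up only $P_i$, and there $S$ is a sum of toric divisors.

The singular locus of $X$ is the disjoint union of $\{z=0\}$, of transversal type $\frac12(1,1,1)$, and the loci $\{x_i=y_i=0\}\subset E_i$, of transversal type $\frac15(1,1,-1)$. These toric singularities are terminal, and they are disjoint from $W$. A log resolution is obtained by blowing up $\{z=0\}$ and taking toric resolutions over the $P_i$. Since $2H$ and $5E$ are Cartier, (1) follows. Part (2) holds because both weights on the $i$-th plane equal one.

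As a section of $M$, the element $w_iw_j$ has divisor $S_i+S_j+5\sum_{l\neq i,j}E_l$, which contains $W$. A point outside $W$ misses $S_i$ and $S_j$ for some $i\neq j$. If it lies on $E_l$, we may take $i=l$, because $S_l\cap E_l=\emptyset$. This proves (3).

For small rational $\epsilon>0$, the divisor $H-\epsilon E$ is ample, and
$$(5-4\epsilon)L\sim_\Q(1-\epsilon)M+(H-\epsilon E).$$
So $L$ is big, and by (3) it is positive on every curve not contained in $W$. It is nef on $W$ by (2).
\end{proof}

\section{Potentially non-klt locus}\label{sec-pnklt}

In this section, we describe the sections of $mL$ and $-mK_X$ along $Z$. We begin with the extension theorem.

\begin{proposition}\label{prop-extension}
For every $m\geq1$, the image of the restriction map $H^0(X,mL)\to H^0(Z,\OO_Z(m))$ is $B_m$.
\end{proposition}

\begin{proof}
Write $J_i=\{f\in R\mid v_i(f)\geq m\}$. If $f\in R_m\cap J_i$, then $f$ modulo $I_i$ is a ternary form of degree $m$ with multiplicity at least $m$ at $P_i$. Such a form lies in $k[x_i,y_i]$. So the image is contained in $B_m$.

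Conversely, let $g\in B_m$, represented by $g_i\in k[x_i,y_i]$ for each $i$. Write $g_i=g_1+qh_i$ in $k[z]$, and put $f=g_1+\sum w_ih_i\in R_m$. Then $f|_Z=g$ and $f\equiv g_i\bmod I_i$. Hence the condition
\begin{equation}\tag{$*_d$}
f\in J_i+I_i^d\quad\text{for all }i
\end{equation}
holds for $d=1$. If $(*_d)$ holds and $5d\geq m$, then $I_i^d\subset J_i$, and $f$ is the required section by \eqref{eq-sections}. It remains to pass from $(*_d)$ to $(*_{d+1})$, without changing $f|_Z$, when $d\geq1$ and $5d<m$. Note that then $m-4d-2\geq0$.

Fix $i$. By $(*_d)$, we can write
$$f\equiv\sum_{|\alpha|=d}c_\alpha(z)w^\alpha\mod J_i+I_i^{d+1},$$
where $w^\alpha$ runs over the monomials in the $w_j$ with $j\neq i$, and $\deg c_\alpha=m-2d$. Ternary forms of degree $e$ realize every $e$-jet at a point, and $q(P_i)\neq0$. So there are forms $c'_\alpha$ of degree $m-4d-2$ with
$$\mult_{P_i}(c_\alpha-q^{d+1}c'_\alpha)\geq m-4d-1\geq m-5d.$$
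Set $f_i=w_i^{d+1}\sum c'_\alpha w^\alpha\in R_m$. Since $w_i\equiv q\bmod I_i$, we get $f-f_i\in J_i+I_i^{d+1}$. On the other hand, $f_i\in I_j^{d+1}$ for every $j\neq i$, and $f_i|_Z=0$. Thus $f-\sum_if_i$ satisfies $(*_{d+1})$ and restricts to $g$.
\end{proof}

Next we show that anticanonical divisors are at least as singular as $S$ along $Z$ and along the $W_i$.

\begin{proposition}\label{prop-forced}
Let $f$ be a nonzero section of $-mK_X$.
\begin{enumerate}
\item $\ord_Zf\geq rm$, and $\ord_{W_i}f\geq(r-1)m$ for all $i$.
\item If $(X,\frac1m\dv f)$ is lc, then the initial form of $f$ along $Z$ is $g\,(w_1\cdots w_r)^m$, where $g$ is a nonzero element of $B_m$ all of whose zeros have multiplicity at most $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq-sections}, $f\in R$ has degree $(2r+1)m$, and $v_i(f)\geq(5r-4)m$. Put
$$\mu=\ord_Zf=rm-\delta,\qquad\mu_i=\ord_{W_i}f=(r-1)m-\delta_i.$$
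Fix $i$, and expand $f=\sum f_\alpha(z)w^\alpha$ in the $w_j$ with $j\neq i$. For $f_\alpha\neq0$, we have
\begin{equation}\label{eq-coefficients}
\deg f_\alpha=(2r+1)m-2|\alpha|,\qquad\mult_{P_i}f_\alpha\geq(5r-4)m-5|\alpha|.
\end{equation}
The ideal of $Z$ is $(q)+I_i$. Hence $\mu=\min(|\alpha|+\ord_qf_\alpha)$ and $\mu_i=\min|\alpha|$, the minima being taken over the nonzero $f_\alpha$.

Choose $f_\alpha\neq0$ with $|\alpha|=\mu_i$, and let $\beta=\ord_qf_\alpha$. The form $f_\alpha/q^\beta$ has the same multiplicity at $P_i$ as $f_\alpha$, and this multiplicity is at most its degree. So \eqref{eq-coefficients} gives
$$2\beta\leq(5-3r)m+3\mu_i=2m-3\delta_i.$$
Therefore $\mu\leq\mu_i+\beta\leq rm-\frac52\delta_i$, that is,
\begin{equation}\label{eq-mirror}
\delta_i\leq\tfrac25\delta.
\end{equation}

The initial form of $f$ along $Z$ is a form of degree $\mu$ in $w_1,\dots,w_r$ with coefficients in $k[z]/(q)$. By the expansion above, it lies in $(w_j:j\neq i)^{\mu_i}$ for each $i$. Thus every monomial $w_1^{\gamma_1}\cdots w_r^{\gamma_r}$ occurring in it satisfies
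\begin{equation}\label{eq-convex}
\mu-\gamma_i\geq\mu_i\quad\text{for all }i.
\end{equation}
Summing over $i$ gives $(r-1)\mu\geq\sum\mu_i$. Together with \eqref{eq-mirror}, this yields
$$(r-1)\delta\leq\sum_i\delta_i\leq\tfrac{2r}5\delta.$$
Since $5(r-1)>2r$, we conclude that $\delta\leq0$, and then $\delta_i\leq0$. This proves (1).

Suppose that $(X,\frac1m\dv f)$ is lc. As $Z$ has codimension $r$, we have $\mu\leq rm$, so $\delta=0$. Now \eqref{eq-convex} gives $\gamma_i\leq m+\delta_i\leq m$, while $\sum\gamma_i=rm$. Hence the initial form is $g\,(w_1\cdots w_r)^m$ for some nonzero $g\in k[z]/(q)$.

Fix $i$ again, and substitute $w_i=q-\sum_{j\neq i}w_j$ in this form. We find that $f_{(m,\dots,m)}=q^mg_i$ with $g_i\equiv g\bmod q$. By \eqref{eq-coefficients}, $g_i$ has degree $m$ and multiplicity at least $m$ at $P_i$. So $g_i\in k[x_i,y_i]$, and $g\in B_m$. The bound on the zeros of $g$ is Lemma \ref{lem-adjunction}.
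\end{proof}

\begin{corollary}\label{cor-pnklt}
The divisor $-K_X$ is big, $X$ is potentially lc, and $\pnklt(X)=W$.
\end{corollary}

\begin{proof}
We have $-K_X\sim S+L$. Since $L$ is nef and big, its asymptotic order along every prime divisor $F$ over $X$ is zero. So $\overline a(F;X)\geq a(F;X,S)\geq-1$.

The valuation $\ord_{W_i}$ has discrepancy $r-2$. By Proposition \ref{prop-forced} (1), its potential discrepancy is at most $-1$. Hence $W\subseteq\pnklt(X)$.

For the reverse inclusion, choose a rational $0<\epsilon<1$ such that $A+\epsilon S$ is ample, and write
$$-K_X\sim_\Q(1-\epsilon)S+\lambda M+(A+\epsilon S).$$
If the center of $F$ is not contained in $W$, then Lemma \ref{lem-basic} gives
$$\overline a(F;X)+1\geq a(F;X)+1-(1-\epsilon)\ord_FS\geq\epsilon\,(a(F;X)+1)\geq\epsilon.\qedhere$$
\end{proof}

\section{Characterization of Calabi-Yau type}\label{sec-cy}

In this section, we finish the proof of Theorem \ref{main2}.

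\begin{theorem}\label{thm-cy}
\begin{enumerate}
\item $L$ is semiample if and only if $\Gamma$ is finite. In this case, $(X,S)$ has a complement.
\item If $X$ has an $m$-complement, then $\Gamma$ preserves a subset of $Z$ with at least $2$ and at most $2m$ points. In particular, $\Gamma$ is finite or preserves a set of two points.
\item In characteristic zero, $X$ is of Calabi-Yau type if and only if $\Gamma$ is finite or preserves a set of two points.
\end{enumerate}
\end{theorem}

\begin{proof}
Recall that a subgroup of $\operatorname{PGL}_2(k)$ preserving a finite set of at least three points is finite.

(1) By Lemma \ref{lem-basic}, the stable base locus of $L$ lies in $W$. Sections of $mL|_{W_i}$ are pulled back by $\rho_i$, and every fiber of $\rho_i$ meets $Z$. So by Proposition \ref{prop-extension}, $L$ is semiample if and only if some $B_m$ with $m>0$ has no base point on $Z$. By Lemma \ref{lem-invariants}, this is equivalent to the finiteness of $\Gamma$. The last assertion follows from Theorem \ref{thm-tanaka}.

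(2) Take the zero set of the element $g$ of Proposition \ref{prop-forced} (2). Its divisor is invariant, has degree $2m$, and has multiplicities at most $m$.

(3) It remains to treat the case where $\Gamma$ preserves $\{x,y\}$ with $x\neq y$. By Lemma \ref{lem-invariants} and Proposition \ref{prop-extension}, there is $f\in H^0(X,2L)$ with $\dv(f|_Z)=2x+2y$. For $l$ sufficiently divisible, Lemma \ref{lem-basic} shows that $2lL$ is generated outside $W$ by sections vanishing on $W$. Let $D$ be a general member of the linear system spanned by these sections and $f^l$, and put $\Delta=\frac1{2l}D$.

By Bertini's theorem, $(X,S+\Delta)$ is lc outside $W$. We have $\Delta|_Z=x+y$. The divisor $\Delta|_{W_i}$ is a combination of fibers of $\rho_i$, and its coefficients are at most one because those of $\Delta|_Z$ are. So $(Z,\Delta|_Z)$ and $(W_i,\Delta|_{W_i})$ are lc. Applying Theorem \ref{thm-kawakita} successively to the components of $S$, we find that $(X,S+\Delta)$ is lc near $Z$ and near each $W_i\setminus Z$.
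\end{proof}

In the following examples, $s$ is an affine coordinate on $Z\simeq\PP^1$.

\begin{example}\label{ex-threefold}
Let $r=2$ and $\operatorname{char}k\neq2$, and take $\sigma_1(s)=-s$ and $\sigma_2(s)=1-s$. Then $\Gamma$ fixes $\infty$ and contains $s\mapsto s+1$. In characteristic zero, the threefold $X$ is not of Calabi-Yau type. In characteristic $p$, the group $\Gamma$ has order $2p$, so $X$ is of Calabi-Yau type. However, every orbit other than $\{\infty\}$ has at least $p$ points, so $X$ has no $m$-complement with $m<p/2$.
\end{example}

\begin{example}\label{ex-large}
Let $r\geq3$, $\zeta\in k\setminus\{0,1\}$ and $c\in k\setminus\{0,-1\}$. Take
$$\sigma_1(s)=\frac1s,\qquad\sigma_2(s)=\frac\zeta s,\qquad\sigma_3(s)=\frac{s+1}{cs-1},$$
and choose the remaining involutions arbitrarily. These formulas define involutions in every characteristic. The group $\Gamma$ contains $s\mapsto\zeta s$, and $\sigma_3$ maps $0$ and $\infty$ into $k^*$. Hence every orbit contains a coset of the subgroup $\langle\zeta\rangle\subset k^*$.

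If $\zeta$ is not a root of unity, then $X$ is not of Calabi-Yau type. If $k=\overline\F_p$, then $\Gamma$ is defined over a finite field, so it is finite and $X$ is of Calabi-Yau type. But $B_m=0$ whenever $0<2m<\#\langle\zeta\rangle$, and $X$ has no $m$-complement for such $m$.
\end{example}

\section{Unboundedness of complements}\label{sec-unbounded}

In this section, $k=\overline\F_p$. Then $\Gamma$ is finite, and the semiample and big divisor $L$ defines a birational contraction $\varphi:X\to\overline X$. With $\overline S=\varphi_*S$, we have
$$K_X+S=\varphi^*(K_{\overline X}+\overline S),$$
and $(\overline X,\overline S)$ is an lc Fano pair. If $\overline S+\overline\Delta$ is an $m$-complement of it, then $S+\varphi^*\overline\Delta$ is an $m$-complement of $(X,S)$. The same holds over any open subset of $\overline X$.

We first show that wild stabilizers obstruct complements locally.

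\begin{proposition}\label{prop-local}
Suppose that $\Gamma$ contains a group of translations $s\mapsto s+b$ of order $Q$. If $(\overline X,\overline S)$ has an $m$-complement on a neighborhood $U$ of $\varphi(\infty)$, then $Q\leq4m$.
\end{proposition}

\begin{proof}
The complement gives a section $f$ of $mL$ on $\varphi^{-1}(U)$ such that $(X,S+\frac1m\dv f)$ is lc there. By Lemma \ref{lem-adjunction}, $g=f|_Z$ is a nonzero rational section of $\OO_Z(m)$ with $0\leq\ord_\infty g\leq m$.

The morphism $\varphi$ contracts the fibers of $\rho_i:W_i\to\PP^1$, so $W_i\cap\varphi^{-1}(U)$ is a union of fibers. Hence $f|_{W_i}$ is a pull-back. It follows that $g$ is invariant under the linearization of $\sigma_i$ on $\OO_Z(1)=\rho_i^*\OO(1)$. Now $\OO_Z(1)\simeq T_Z$, and two linearizations of an involution differ by a sign. Therefore $g^2$ is a rational section of $T_Z^{\otimes2m}$ that is invariant under the natural action of $\Gamma$.

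Write $g^2=h(s)\,\partial_s^{\otimes2m}$. The field $\partial_s$ is translation invariant and has a double zero at $\infty$, so $-4m\leq\ord_\infty h\leq-2m$. The function $h$ is invariant under the given translations, and the quotient map by them is totally ramified at $\infty$. Hence $Q$ divides $\ord_\infty h$.
\end{proof}

\begin{theorem}\label{thm-pairs}
Parts $(2)$ and $(3)$ of Theorem \ref{main1} hold.
\end{theorem}

\begin{proof}
For (2), take Example \ref{ex-large} with $r=n-1$ and $\zeta$ of order greater than $\max\{60,4N+1\}$. By Theorem \ref{thm-dickson}, after a change of coordinate $\Gamma$ is $\operatorname{PSL}_2(\F_Q)$ or $\operatorname{PGL}_2(\F_Q)$. It has an orbit with $Q+1$ points, so $Q>4N$. It also contains the translations by $\F_Q$. Now apply Proposition \ref{prop-local}.

For (3), take Example \ref{ex-threefold}. Here $S_1=W_2$ and $S_2=W_1$ are contracted by $\varphi$, so $\overline S=0$ and $\overline X$ is an lc Fano threefold. An $m$-complement of $\overline X$ gives one of $X$, and so $m\geq p/2$.
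\end{proof}

For $r\geq3$, the boundary $\overline S$ is not zero. We remove it by passing to a family of cones over a plane cubic that degenerates along $S$.

\begin{theorem}\label{thm-fano}
There is an lc Fano variety $\overline Y$ of dimension $r+3$ such that $B_m\neq0$ whenever $\overline Y$ has an $m$-complement. Consequently, part $(1)$ of Theorem \ref{main1} holds.
\end{theorem}

\begin{proof}
Let $C=\{F(a_0,a_1,a_2)=0\}$ be a smooth plane cubic meeting the line $a_2=0$ transversally. Let $w\in H^0(X,S)$ define the Cartier divisor $S$. Choose a Cartier divisor $D$ such that $D$ and $D+S$ are very ample. Consider the bundle of one-dimensional quotients
$$\PP=\PP_X\big(\OO(D)\oplus\OO(D)\oplus\OO(D+S)\oplus\OO\big),$$
with tautological class $\xi$ and fiber coordinates $u_0,u_1,u_2,u_3$. These are sections of $\xi-D$, $\xi-D$, $\xi-D-S$ and $\xi$, respectively. Define
$$Y=\{F(u_0,u_1,wu_2)=0\}\subset\PP,$$
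with projection $h:Y\to X$. It contains the section $X'=\{u_0=u_1=u_2=0\}$, on which $\xi$ is trivial.

The scheme $Y$ is Cohen-Macaulay and flat over $X$. Its fibers are normal cubic cones over $X\setminus S$, and reduced unions of three planes over $S$. So $Y$ is irreducible and regular in codimension one, hence normal. Since $K_\PP\sim K_X+3D+S-4\xi$ and $Y\sim3\xi-3D$, adjunction gives
\begin{equation}\label{eq-KY}
-K_Y\sim\xi+h^*L.
\end{equation}
The system $|\xi|$ is base point free, and the morphism it defines is injective outside $X'$. Thus $-K_Y$ is semiample and big.

We claim that $Y$ is lc and that the copy of $Z$ in $X'$ is an lc center. We may work over an open set $U\subset X$ trivializing $D$, $S$ and $10K_X$. The functions
$$(a_0,a_1,a_2)=(u_0/u_3,\ u_1/u_3,\ wu_2/u_3)$$
identify $Y$ birationally with the product of $U$ and the affine cone over $C$. Hence $Y$ is birational to $Y'=U\times C\times\PP^1$, where $\PP^1$ has coordinate $t=a_0$. Let $\omega$ be the Poincar\'e residue of $da_0\wedge da_1\wedge da_2/F$. On $C\times\PP^1$ it equals $\omega_C\wedge dt/t$, for a nowhere vanishing form $\omega_C$ on $C$.

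Put $G=\{u_3=0\}\subset Y$ and $G'=\{t=0\}+\{t=\infty\}\subset Y'$. By the residue formula for a hypersurface, $\omega/w$ generates $\omega_{Y/U}(G)$. It also generates $\omega_{Y'/U}(G'+S)$, where $S$ is pulled back to $Y'$. So one rational pluricanonical form generates both $10(K_Y+G)$ and $10(K_{Y'}+G'+S)$, and the two pairs have the same discrepancies. The second pair is lc by Lemma \ref{lem-basic} (1). Hence $(Y,G)$, and therefore $Y$, is lc.

If $U$ meets $Z$, consider the monomial valuation $v$ along the stratum $Z\times C\times\{0\}$ with $v(w_i)=1$ and $v(t)=r+1$. It is an lc place of $(Y',G'+S)$. We have $v(u_0/u_3)=v(u_1/u_3)=r+1$ and $v(u_2/u_3)=1$. So its center on $Y$ is $Z\subset X'$, which is disjoint from $G$. This proves the claim.

Let $Y\to\overline Y$ be the contraction defined by $-K_Y$. It is crepant, so $\overline Y$ is an lc Fano variety. An $m$-complement of $\overline Y$ pulls back to a section of $-mK_Y$ whose zero divisor contains no lc center of $Y$. Restrict this section to $X'$ over the smooth locus of $X$. By \eqref{eq-KY} and the normality of $X$, we obtain a section of $mL$ that is nonzero on $Z$. Thus $B_m\neq0$ by Proposition \ref{prop-extension}.

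For the last assertion, take Example \ref{ex-large} with $r=n-3$ and $\zeta$ of order greater than $2N$.
\end{proof}

\begin{remark}
In characteristic zero, every finite subgroup of $\operatorname{PGL}_2(k)$ preserves a set with at least $2$ and at most $12$ points, so the obstruction above is bounded. The groups $\operatorname{PSL}_2(\F_Q)$ have no such uniform bound. In this sense, Theorem \ref{main1} reflects the failure of Jordan's theorem on finite linear groups in positive characteristic.
\end{remark}

\section{Semipositive pairs without complements}\label{sec-metric}

In this section, $k=\C$. We describe metrics on $L$ by their local weights, so that a section $f$ of $mL$ defines the weight $\frac1m\log|f|$. A metric is semipositive if its weights are plurisubharmonic (psh). The next lemma uses a patching argument in the style of Richberg \cite{R}; compare Koike's semipositive metric on Zariski's example \cite{Koi}.

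\begin{lemma}\label{lem-patching}
Suppose that $W$ is covered by open subsets of $X$ carrying locally Lipschitz psh weights on $L$, any two of which agree on $W$. Then $L$ has a continuous psh weight on $X$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-basic}, $L$ has the psh weight
$$\psi=\frac\lambda2\log\sum_{i<j}|w_iw_j|^2+\psi_A,$$
where $\psi_A$ is a Fubini-Study weight on $A$. It is continuous outside $W$ and tends to $-\infty$ along $W$. Near $W$, we subtract a fixed smooth weight in order to compare weights as functions. Let $d$ be the distance to $W$. By the \L ojasiewicz inequality, we can fix $0<\theta<1$ such that $e^{\theta\psi}\geq c\,d^{1/2}$ near $W$, for some $c>0$.

Choose finitely many open sets $V_a\Subset U_a$ in the smooth locus of $X$ such that the $V_a$ cover $W$ and one of the given weights, say $\phi_a$, is defined near $\overline U_a$. On overlaps, $\phi_a-\phi_b=O(d)$. For a small $\eta>0$, choose smooth functions $\chi_a$ equal to $0$ on $V_a$ and to $-\eta$ outside a compact subset of $U_a$, such that $\psi+\chi_a$ is psh. This is possible because $\psi_A$ is strictly psh. The weights
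$$\widetilde\phi_a=\log\left(e^{\phi_a}+e^{(1-\theta)\phi_a+\theta(\psi+\chi_a)}\right)$$
are continuous and psh.

Consider a point of $U_a\cap V_b$ at which $\chi_a=-\eta$, and put $u=e^{\theta(\psi-\phi_a)}$. The function $u$ is bounded, so for some constants $c',C>0$,
$$\widetilde\phi_b-\widetilde\phi_a=\log(1+u)-\log(1+e^{-\theta\eta}u)+O(d)\geq c'd^{1/2}-Cd.$$
This is nonnegative on a small neighborhood $\Omega\subset\bigcup V_b$ of $W$. Hence
$$\widetilde\phi(x)=\max\{\widetilde\phi_a(x)\mid x\in U_a\}$$
is continuous and psh on $\Omega$, since near $\partial U_a$ the $a$-th term can be omitted.

Finally, take an open set $\Omega'$ with $W\subset\Omega'\Subset\Omega$, and a constant $C'$ with $\psi+C'>\widetilde\phi$ near $\partial\Omega'$. The required weight is $\max\{\widetilde\phi,\psi+C'\}$ on $\Omega'$ and $\psi+C'$ elsewhere.
\end{proof}

\begin{theorem}\label{thm-metric}
Suppose that $q=z_0^2+z_1^2+z_2^2$ and that the points $P_i$ are real. Then $L=-(K_X+S)$ has a continuous semipositive metric.
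\end{theorem}

\begin{proof}
Choose $x_i,y_i,t_i$ to be real orthonormal coordinates. Then $q=x_i^2+y_i^2+t_i^2$, and $\sigma_i$ is the reflection $t_i\mapsto-t_i$. On the affine cone $\operatorname{Spec}R$, define
$$\Psi_i=|x_i|^2+|y_i|^2+|x_i^2+y_i^2|.$$
This function is locally Lipschitz and homogeneous of degree two, and $\log\Psi_i$ is psh. The sections $x_i,y_i$ generate $L$ near $W_i$, so $\frac12\log\Psi_i$ is a locally Lipschitz psh weight on $L$ near $W_i$. On the cone over $Z$, we have $x_i^2+y_i^2=-t_i^2$, and hence
\begin{equation}\label{eq-agree}
\Psi_i=|z_0|^2+|z_1|^2+|z_2|^2\quad\text{for every }i.
\end{equation}
Thus the restrictions of the $\frac12\log\Psi_i$ to the $W_i$ define a single weight on $L|_W$. By Lemma \ref{lem-patching}, it suffices to extend it to a locally Lipschitz psh weight near each point of $W$. Near a point of $W_i\setminus Z$, we use $\frac12\log\Psi_i$.

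Let $x\in Z$. Two distinct real lines meet in a real point, and $Z$ has no real points. So we can choose $i$ with $t_j(x)\neq0$ for all $j\neq i$. For each such $j$, let $\tau_j$ be the map that replaces
$$t_j\ \text{ by }\ t_j\sqrt{1-w_j/t_j^2},\qquad w_j\ \text{ by }\ 0,$$
and keeps $x_j$, $y_j$ and the other $w_l$ fixed. We take the branch of the square root near $1$. This map replaces $q$ by $q-w_j$. It is therefore a $\C^*$-equivariant holomorphic map from the cone over a neighborhood of $x$ to $\operatorname{Spec}R$. It is the identity on $\{w_j=0\}$, it preserves $\Psi_j$, and it maps the cone over $W_j$ into the cone over $Z$.

Let $\tau$ be the composition of the $\tau_j$, $j\neq i$, in any order. Over $W_i$, it is the identity. Over $W_j$ with $j\neq i$, it equals $\tau_j$, and \eqref{eq-agree} gives $\Psi_i\circ\tau=\Psi_j\circ\tau_j=\Psi_j$. So $\frac12\log(\Psi_i\circ\tau)$ is the required extension near $x$.
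\end{proof}

\begin{example}\label{ex-real}
In Theorem \ref{thm-metric}, take $r=3$ and
$$P_1=(1:0:0),\qquad P_2=(3:4:0),\qquad P_3=(3:0:4).$$
Then $\sigma_1\sigma_2$ is a rotation with eigenvalue $\big((3+4\sqrt{-1})/5\big)^2$. This number is not an algebraic integer, so the rotation has infinite order. Its only periodic points on $Z$ are the two points of $Z\cap\{z_2=0\}$. The reflection $\sigma_3$ does not preserve the line $z_2=0$, so it does not preserve this pair. By Theorem \ref{thm-cy}, the fourfold $X$ is not of Calabi-Yau type. This proves Theorem \ref{main3}.
\end{example}

\end{document}
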